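\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\title{Absence of Localization for the Anderson Model with $1/r$ Hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a quantum particle on $\ZZ$ in a random potential, with hopping
amplitudes that decay like $1/r$, in the sense that the band function is
piecewise Lipschitz and has a jump. This is the borderline decay at which the
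arguments of Anderson and Levitov predict that localization breaks down. We
prove that, for every independent, identically distributed potential with a
density, the Hamiltonian almost surely has no eigenvalues, however strong the
disorder and however small the jump. If the band function has a strictly
positive slope between its jumps, the same holds for every stationary
potential. For the hopping amplitude $g/(in)$ we show moreover that the
spectrum is purely singular continuous for uniform disorder wider than the band,
and for Cauchy disorder of any width. The proofs use the position as a conjugate
operator, as De Bi\`evre and Pul\'e did for magnetic edge states.
\end{abstract}

\section{Introduction}

Consider a particle on a one-dimensional lattice with widely scattered site
energies, and suppose it can hop over a distance $r$ with an amplitude of size
$r^{-\alpha}$. Two sites hybridize if their energies differ by less than the
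amplitude connecting them. The expected number of partners of a given site is
therefore proportional to $\sum_r r^{-\alpha}$. If $\alpha>1$ this number is
small at strong disorder, and the particle should stay where it is. If
$\alpha=1$ the particle meets a new partner at a fixed fraction of all length
scales, and no amount of disorder should confine it. This borderline goes back
to Anderson \cite{an}. Levitov \cite{le} argued that localization fails on it,
and models with such hopping have since become standard examples of critical
states, neither localized nor uniformly extended \cite{mf,em}.

The count of resonances is not a proof, and its conclusion can be wrong. What
matters is not the bare amplitude but the effective one, obtained by summing
over all intermediate sites, and this sum may cancel. For the positive kernel
$|n|^{-\alpha}$, the physics literature finds that such screening does occur and
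leaves most states localized even for $\alpha<1$ \cite{bm,dk}. A proof of
delocalization has to exclude screening, in a regime where no expansion in the
hopping converges.

In this paper we do so for the Hamiltonians
\begin{equation}\label{H}
(H\psi)(m)=\sum_{n\in\ZZ}t(m-n)\psi(n)+V(m)\psi(m)
\end{equation}
on $\ell^2(\ZZ)$ whose band function, the Fourier series of $t$, is piecewise
Lipschitz and discontinuous. The jumps give $t$ a tail of order $1/n$. Two
examples to keep in mind are, for $n\neq0$,
\begin{equation}\label{ex}
t(n)=\frac{g}{in}\qquad\hbox{and}\qquad
t(n)=\delta_{|n|,1}+g\,\frac{\sin k_0n}{n}\quad(0<k_0<\pi).
\end{equation}
The first gives the Lax matrix of the Calogero--Moser system, which was
proposed as a critical random ensemble in \cite{bgs}. The second is the usual
Anderson model with an arbitrarily weak real tail added.

We show that $H$ almost surely has no eigenvalues if the $V(n)$ are independent
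and have a common density (Theorem \ref{iid}). There is no condition on the
strength of the disorder or on the energy. When the band function has a
positive slope, as in the first example, independence is not needed either:
Bernoulli, quasi-periodic and all other stationary potentials are allowed
(Theorem \ref{stat}). For the first example we also study the nature of the
continuous spectrum. The density of states never exceeds its free value
$1/2\pi g$, and absolutely continuous spectrum can occur only where it equals
that value (Theorem \ref{sc}). This yields models with independent, identically
distributed potentials and purely singular continuous spectrum (Corollary
\ref{sccor}).

The method comes from the work of De Bi\`evre and Pul\'e \cite{dp} on edge
states in a magnetic field. They took the coordinate $Y$ along the edge as the
conjugate operator. The impurity potential then drops out of $i[H,Y]$, and the
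remaining velocity has a definite sign because the band functions are monotone.
On a lattice, a strictly monotone band function must jump back somewhere. We
observe that each jump adds a term of rank one to $i[H,Y]$, and that this term
is precisely the $1/n$ tail of the hopping (Proposition \ref{com}). The virial
theorem then ties the strength with which a bound state couples to the tail to
its mean velocity, whatever the potential. A positive velocity thus forbids
screening. For a general band function, the same identity expresses the
coupling as the boundary value of an analytic function, which cannot vanish on
a set of positive measure.

The rigorous results on (\ref{H}) known to us lie on the localized side.
Aizenman and Molchanov \cite{am} proved pure point spectrum at large disorder
when $\sum|t(n)|^s<\infty$ for some $s<1$, which covers every $\alpha>1$.
Theorem \ref{iid} shows that this range of exponents is optimal. For faster
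power decay, Simon and Spencer \cite{ss} excluded absolutely continuous
spectrum and Jak\v si\'c and Molchanov \cite{jm} proved localization, without
assuming a large coupling. The recent preprint \cite{oa} obtains extended
states for nearest neighbour hopping, but in three or more dimensions and at
weak disorder.

The closest earlier work is that of Aizenman and Warzel \cite{aw}. Building on
\cite{sw}, they showed that resonances destroy point spectrum if the effective
tunnelling amplitudes are not summable. Step 2 in the proof of Theorem
\ref{iid} is a variant of their argument. What is new is the lower bound on
those amplitudes. The rank one commutator of the first example is classical in
the theory of integrable systems \cite{kks}, and the interlacing it implies has
a counterpart for the Benjamin--Ono Lax operator \cite{gk}. In Section
\ref{scsec} we also use a zero-one law of Jak\v si\'c and Last \cite{jl}, a
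multiplicity bound of Voiculescu \cite{vo}, and slowly varying shifts of the
kind used to prove the Mermin--Wagner theorem \cite{pf}.

Let us state what is not done here. We do not treat $r^{-d}$ hopping in
dimension $d\geq2$, where the singular part of the commutator has infinite
rank, nor the kernel $1/|n|$, whose band function is unbounded. We exclude
absolutely continuous spectrum only for the first example in (\ref{ex}), and
for that example the case of weak bounded disorder remains open.

\section{The free Hamiltonian: band function and velocity}

Let $\varepsilon$ be a real function on $\RR/2\pi\ZZ$. We assume throughout
that there are $J\geq1$ distinct points $k_1,\dots,k_J$ such that $\varepsilon$
is Lipschitz on each of the open arcs between them, and that
$$
c_j=\frac{\varepsilon(k_j-0)-\varepsilon(k_j+0)}{2\pi}\neq0,\qquad j=1,\dots,J.
$$
Write $\varepsilon'$ for the derivative on the arcs, and set
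$$
t(n)=\int_0^{2\pi}\varepsilon(k)e^{ikn}\frac{dk}{2\pi},\qquad
u(n)=\int_0^{2\pi}\varepsilon'(k)e^{ikn}\frac{dk}{2\pi},\qquad
\kappa(n)=\sum_{j=1}^Jc_je^{ik_jn}.
$$
The matrices $H_0(m,n)=t(m-n)$ and $U(m,n)=u(m-n)$ define bounded self-adjoint
operators, and $u(n)\to0$ as $|n|\to\infty$. An integration by parts gives
\begin{equation}\label{parts}
in\,t(n)=\kappa(n)-u(n).
\end{equation}
Hence $t(n)=\kappa(n)/in+o(1/n)$. Conversely, every Hermitian hopping of the
form $\kappa(n)/in+r(n)$, with $\sum|n\,r(n)|<\infty$, belongs to our class.
The first example in (\ref{ex}), with $t(0)=0$, is the {\it sawtooth}
\begin{equation}\label{saw}
\varepsilon(k)=g(k-\pi),\quad 0<k<2\pi,\qquad g>0,
\end{equation}
for which $J=1$, $\kappa\equiv g$ and $U=g$.

Let $Y$ be multiplication by $n$ and let $e_j(n)=e^{ik_jn}$. Formally,
(\ref{parts}) reads
$$
i[H_0,Y]=U-\sum_jc_j|e_j\rangle\langle e_j|.
$$
Since $e_j\notin\ell^2$, we shall work with bounded functions of $Y$. For
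integers $L\geq1$ and for $\im w>0$, define
\begin{equation}\label{AbP}
A_L(n)=\frac1{1+in/L},\qquad b_L(n)=\frac{(2L\im w)^{1/2}}{n+Lw},\qquad
P_L(n)=|b_L(n)|^2 .
\end{equation}
We regard $A_L$ and $P_L$ as multiplication operators and $b_L$ as a vector.
The trace norm and the Hilbert--Schmidt norm of an operator are denoted by
$\|\cdot\|_1$ and $\|\cdot\|_2$. The following lemma lists the elementary facts
that we need.

\begin{lem}\label{elem}
\begin{itemize}
\item[(i)] $\kappa$ does not vanish at $J$ consecutive integers.
\item[(ii)] $\|A_L\|\leq1$, $|A_L(n)-1|\leq|n|/L$, $\|A_L\|_2^2\leq(1+\pi)L$, and
$$
L\,(A_L(m)-A_L(n))=-i(m-n)A_L(m)A_L(n).
$$
\item[(iii)] For fixed $w$, $\tr P_L\to2\pi$ and $\|P_L\|\to0$ as
$L\to\infty$. If $(X_n)$ is a stationary ergodic sequence of integrable random
variables, then $\sum_nP_L(n)X_n\to2\pi\,\EE X_0$ in $L^1$.
\end{itemize}
\end{lem}

The proof is given in Section \ref{lemmas}. Now let $V$ be any real sequence,
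bounded or not, so that $H=H_0+V$ is self-adjoint on the domain of $V$. Bounded
functions of $Y$ preserve this domain and commute with $V$. This gives the
identity on which the paper rests.

\begin{pro}\label{com}
For every $V$ and every $L$,
\begin{equation}\label{F}
F_L:=A_LUA_L+L[H,A_L]=\sum_{j=1}^Jc_j\,|A_Le_j\rangle\langle A_L^*e_j| .
\end{equation}
In particular, $F_L$ has rank at most $J$.
\end{pro}

\noindent{\bf Proof:} By Lemma \ref{elem}(ii), the $(m,n)$ entry of
$L[H,A_L]=L[H_0,A_L]$ is $i(m-n)t(m-n)A_L(m)A_L(n)$. Now insert (\ref{parts}).
\qed

\begin{cor}\label{gauge}
Let $\varepsilon$ be the sawtooth (\ref{saw}). For every $V$:

\noindent(i) $\|[H,A_L]\|_1\leq2g(1+\pi)$.

\noindent(ii) If $B$ is the unitary operator of multiplication by
$(n+Lw)/(n+L\bar w)$, then
\begin{equation}\label{darboux}
B^*(H+gP_L)B=H+g\,|b_L\rangle\langle b_L| .
\end{equation}
\end{cor}

\noindent{\bf Proof:} Both $A_LUA_L=gA_L^2$ and $F_L$ have trace norm
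$g\|A_L\|_2^2$, which gives (i). The two sides of (\ref{darboux}) have the same
diagonal. Their off-diagonal entries agree because
$\overline{B(m)}B(n)-1=i(m-n)b_L(m)\overline{b_L(n)}$. \qed

\section{Adding an impurity potential}

We now take $V$ to be random. Our main result is the following.

\begin{thm}\label{iid}
Let the $V(n)$ be independent and identically distributed, with a probability
density $\mu$. Then, almost surely, $H$ has no eigenvalues.
\end{thm}

By the RAGE theorem, this has a dynamical reformulation.

\begin{cor}
Under the hypotheses of Theorem \ref{iid}, almost surely, for all
$\psi\in\ell^2(\ZZ)$ and all $n$,
$$
\lim_{T\to\infty}\frac1T\int_0^T|(e^{-isH}\psi)(n)|^2\,ds=0 .
$$
\end{cor}

When the velocity has a sign, we can drop all assumptions on the disorder
except stationarity.

\begin{thm}\label{stat}
Suppose that $\varepsilon'\geq\gamma$ almost everywhere, for some $\gamma>0$.
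Let $V$ be any stationary sequence of real random variables. Then, almost
surely, $H$ has no eigenvalues.
\end{thm}

Note that some homogeneity is needed: a single large impurity does produce an
eigenvalue. We prove the second theorem first, since it shows the role of the
positive commutator most directly.

\medskip
\noindent{\bf Proof of Theorem \ref{stat}:} Fix $E_0>0$. Let $\Pi_E$ be the
eigenprojections of $H$ with $|E|\leq E_0$, and let $\Pi=\sum_E\Pi_E$. By
stationarity it suffices to show that $\EE\,\Pi(0,0)=0$. Write $A=A_L$ and
$$
\Delta^2=\sum_E\|[A,\Pi_E]\|_2^2=\sum_{m,n}|A(m)-A(n)|^2\sum_E|\Pi_E(m,n)|^2 .
$$
The last sum over $E$ is measurable, by Wiener's theorem. Its expectation is a
function $q(m-n)$ with $\sum_rq(r)=\EE\,\Pi(0,0)\leq1$. By Lemma \ref{elem}(ii)
and dominated convergence,
\begin{equation}\label{Delta}
\EE\Delta^2\leq(1+\pi)L\sum_rq(r)\min(4,r^2/L^2)=o(L).
\end{equation}

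Fix $N,\theta>0$. Partition $[-E_0,E_0]$ into at most $2E_0L/N+1$ intervals $I$
of length at most $N/L$, and put $\Pi_I=\sum_{E\in I}\Pi_E$. By Proposition
\ref{com}, the operator $\Phi=\sum_I\Pi_IF_L\Pi_I$ has rank at most
$p=J(2E_0L/N+1)$. Moreover $\Phi=\Psi+R$, where
$$
\Psi=\sum_I\Pi_IAUA\,\Pi_I,\qquad
R=\sum_I\sum_{E,E'\in I}L(E-E')\,\Pi_EA\,\Pi_{E'} .
$$
We have $\|\Psi\|\leq\|U\|$ and $\|R\|_2\leq N\Delta$. Multiplying
$\Phi=\Psi+R$ by the projection onto the range of $\Phi$, we find
$\|\Phi\|_1\leq p\|U\|+\sqrt p\,N\Delta$. Let $\chi$ be the projection onto the
sites $|n|\leq\theta L$ and let $\ell=\tr\chi$. Then
\begin{equation}\label{upper}
|\tr\chi\Psi|\leq p\|U\|+(\sqrt p+\sqrt\ell)N\Delta .
\end{equation}

For a lower bound, write
$\tr\chi\Psi=\sum_I\tr\,(A^*\Pi_I\chi)^*\,U\,(A\Pi_I\chi)$. We have
$$
(A-1)\Pi_I\chi=[A,\Pi_I]\chi+\Pi_I(A-1)\chi ,
$$
and $\sum_I\|[A,\Pi_I]\|_2^2\leq\Delta^2$, because
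$\|[A,\Pi_I]\|_2^2=\|\Pi_IA(1-\Pi_I)\|_2^2+\|(1-\Pi_I)A\Pi_I\|_2^2$. Hence
$$
\Bigl(\sum_I\|(A-1)\Pi_I\chi\|_2^2\Bigr)^{1/2}\leq\Delta+\theta\sqrt\ell ,
$$
and the same holds for $A^*$. Since $\sum_I\|\Pi_I\chi\|_2^2=\tr\chi\Pi\leq\ell$
and $U\geq\gamma$, it follows that
\begin{equation}\label{lower}
\re\tr\chi\Psi\geq\gamma\tr\chi\Pi-2\|U\|\sqrt\ell\,(\Delta+\theta\sqrt\ell).
\end{equation}
Combine (\ref{upper}) and (\ref{lower}), take expectations, divide by $\ell$
and let $L\to\infty$. In view of (\ref{Delta}), this gives
$$
\gamma\,\EE\,\Pi(0,0)\leq\|U\|\Bigl(2\theta+\frac{JE_0}{N\theta}\Bigr).
$$
We conclude by letting $N\to\infty$ and then $\theta\to0$. \qed

For the remaining proofs we need some notation. Let $G(z)=(H-z)^{-1}$, with
matrix elements $G(m,n;z)$, and let $\nu_n$ be the spectral measure of
$\delta_n$. By the resolvent equation,
\begin{equation}\label{self}
G(n,n;z)=\frac1{V(n)-\Gamma_n(z)},
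\end{equation}
where $\Gamma_n$ maps the upper half plane to itself and does not depend on
$V(n)$. As $z\to i\infty$, $zG(z)\to-1$ strongly. Since $\delta_n$ is in the
domain of $H$, we also have
\begin{equation}\label{infty}
z^2G(m,n;z)\to-t(m-n)\qquad(m\neq n).
\end{equation}
We shall use Privalov's uniqueness theorem \cite{ko}: a function analytic in
the upper half plane, with nontangential limit zero on a set of positive
Lebesgue measure, vanishes identically.

\medskip
\noindent{\bf Proof of Theorem \ref{iid}:} Given $E\in\RR$, call the site $n$
{\it regular} if $\int(x-E)^{-2}d\nu_n(x)<\infty$. In that case $G(z)\delta_n$
converges in norm as $z\to E$ nontangentially from either half plane. The limit
$\psi_n$ satisfies $(H-E)\psi_n=\delta_n$. In particular
$\psi_n(m)=\overline{\psi_m(n)}$ for regular $m,n$. For such sites define
\begin{equation}\label{M}
M(m,n)=\langle\psi_m,U\psi_n\rangle-i(m-n)\psi_n(m).
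\end{equation}
We shall show that $M$ has finite rank and is not zero. On the other hand, if
there were eigenvalues, $M$ would decay away from the diagonal. Stationarity
makes these properties incompatible.

\smallskip
{\it Step 1: the matrix $M$.} For regular $m,n$, (\ref{F}) gives
$$
\langle\psi_m,F_L\psi_n\rangle=\langle A_L^*\psi_m,UA_L\psi_n\rangle
+L\,(A_L(m)-A_L(n))\,\psi_n(m).
$$
By Lemma \ref{elem}(ii), this tends to $M(m,n)$ as $L\to\infty$. Hence
\begin{equation}\label{rank}
\hbox{every finite submatrix of $M$ has rank at most $J$.}
\end{equation}
Next, $M(m,n)$ is the nontangential limit at $E$ of the analytic function
$$
M(m,n;z)=\langle\delta_m,G(z)UG(z)\delta_n\rangle-i(m-n)G(m,n;z).
$$
By (\ref{infty}) and (\ref{parts}), $z^2M(m,n;z)\to\kappa(m-n)$ as
$z\to i\infty$. The theorems of Privalov and Fubini now show that, for almost
every $E$, almost surely,
\begin{equation}\label{nonzero}
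M(m,n)\neq0\quad\hbox{whenever $m,n$ are regular and }\kappa(m-n)\neq0 .
\end{equation}

\smallskip
{\it Step 2: resonances.} Fix $E$ and $C\geq2$. Call the site $n$ {\it good} if
it is regular, $\|\psi_n\|\leq C$, $|\psi_n(n)|\geq1/C$, and if the real number
$v_n=V(n)-1/\psi_n(n)$ satisfies
\begin{equation}\label{dens}
\int_{v_n+s}^{v_n+2s}\mu(v)\,dv\geq s/C\qquad\hbox{for }0<s\leq1/C .
\end{equation}
Let $\chi_n$ be the indicator of this event, and let
$a(m)=\EE\,\chi_0\chi_m|\psi_0(m)|$. We claim that
\begin{equation}\label{ell1}
\sum_ma(m)<\infty .
\end{equation}

Suppose that $0$ and $m\neq0$ are good and that $\psi_0(m)\neq0$. Put
$\tau=\psi_0(m)/\psi_m(m)$, so that $|\psi_0(m)|/C\leq|\tau|\leq C^2$. Replace
$V(m)$ by a number $v\neq v_m$. By the rank one resolvent formula the site $0$
remains regular, and $\psi_0$ is replaced by the vector $\psi_0'$ with
$$
\psi_0'(m)=\frac{\tau}{v-v_m},\qquad
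\psi_0'=\psi_0+\bigl(\psi_0'(m)-\psi_0(m)\bigr)\frac{\psi_m}{\psi_m(m)} .
$$
Take $s=|\tau|/C^3$ and $v\in[v_m+s,v_m+2s]$. Then $1\leq|\psi_0'(m)|\leq C^3$
and $\|\psi_0'\|\leq3C^5$. By (\ref{dens}), these values of $v$ have
probability at least $|\psi_0(m)|/C^5$. Resampling $V(m)$ independently does
not change the law of $V$, so
$$
a(m)\leq C^5\,\PP\{0\hbox{ is regular},\ \|\psi_0\|\leq3C^5,\
|\psi_0(m)|\geq1\}.
$$
A vector of norm at most $3C^5$ has at most $9C^{10}$ entries of modulus at
least one. Summing over $m$ gives (\ref{ell1}).

We also have
\begin{equation}\label{beta}
\beta(m):=\EE\,\chi_0\chi_m|\langle\psi_m,U\psi_0\rangle|\to0\qquad
(|m|\to\infty).
\end{equation}
Indeed, truncate each $\psi_n$ to the sites within distance $R$ of $n$. The
resulting error in $\beta(m)$ tends to zero as $R\to\infty$, uniformly in $m$,
by stationarity and dominated convergence. The truncated term is at most
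$C^2(2R+1)\sup_{|j-m|\leq2R}|u(j)|$, which tends to zero for fixed $R$.

\smallskip
{\it Step 3: eigenvalues produce good sites.} Let ${\cal L}$ be the set of
Lebesgue points of $\mu$ at which $\mu>0$. Almost surely $V(0)\in{\cal L}$. Let
$$
{\cal T}=\Bigl\{E\ \Big|\ \sup_{0<\eta<1}\eta^{-1}\im\Gamma_0(E+i\eta)<\infty
\ \hbox{ and }\ \Gamma_0(E+i0)\in{\cal L}\Bigr\}.
$$
This random set does not depend on $V(0)$. If $E$ is an atom of $\nu_0$, then
(\ref{self}) shows that the supremum is finite and that $\Gamma_0(E+i0)=V(0)$.
So, almost surely, all atoms of $\nu_0$ lie in ${\cal T}$.

Assume now that $H$ has eigenvalues with positive probability. By stationarity
$\nu_0$ has atoms with positive probability, and so $\EE\,\nu_0({\cal T})>0$.
It follows from (\ref{self}) that the integral of $\nu_0$ over all real values
of $V(0)$ is Lebesgue measure (spectral averaging, see \cite{sw}). Therefore
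${\cal T}$ has positive Lebesgue measure with positive probability. By Fubini's
theorem we may fix an energy $E$ for which $\PP\{E\in{\cal T}\}>0$ and
(\ref{nonzero}) holds almost surely.

On the event $E\in{\cal T}$ we have $V(0)\neq\Gamma_0(E+i0)$ almost surely.
Since
$$
\|G(E+i\eta)\delta_0\|^2=
\frac{\eta^{-1}\im\Gamma_0(E+i\eta)}{|V(0)-\Gamma_0(E+i\eta)|^2},
$$
the site $0$ is then regular, with $\psi_0(0)\neq0$ and
$v_0=\Gamma_0(E+i0)\in{\cal L}$. Hence $\EE\chi_0>0$ for some $C$, which we fix.

\smallskip
{\it Step 4: conclusion.} The shift is mixing, so
$\EE\chi_0\chi_d\to(\EE\chi_0)^2$ as $d\to\infty$. By Lemma \ref{elem}(i) there
is a $d$ with $\kappa(-d)\neq0$ and $\EE\chi_0\chi_d>0$. By (\ref{nonzero})
there is then a $\delta>0$ such that the events
$$
{\cal B}_n=\{n\hbox{ and }n+d\hbox{ are good},\ |M(n,n+d)|\geq\delta\}
$$
have a common probability $q>0$. Let $\Lambda$ be the set of $n\in[1,N]$ for
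which ${\cal B}_n$ occurs, and let
$$
Z=\sum_{m,n\in\Lambda}|M(m,n+d)| .
$$
Every subset of $\Lambda$ with $J+1$ elements contains two distinct points
$m,n$ with $|M(m,n+d)|\geq\delta/J$. Otherwise the corresponding submatrix
would be strictly diagonally dominant, hence invertible, contrary to
(\ref{rank}). Averaging over all such subsets, we obtain
$$
Z\geq\frac{\delta\,|\Lambda|\,(|\Lambda|-J)}{J^2(J+1)},\qquad\hbox{so that}
\qquad \EE Z\geq\frac{\delta\,(q^2N^2-JN)}{J^2(J+1)} .
$$
But (\ref{M}), (\ref{ell1}) and (\ref{beta}) give
$$
\EE Z\leq N\sum_{|r|\leq N+d}\bigl(\beta(r)+|r|\,a(r)\bigr)=o(N^2).
$$
This is a contradiction for large $N$. \qed

\section{Singular continuous spectrum}\label{scsec}

In this section $\varepsilon$ is the sawtooth (\ref{saw}), so that
$t(n)=g/in$ and the free band has width $2\pi g$. The $V(n)$ are independent,
with a common density $\mu$ that is bounded and lower semicontinuous. The
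uniform, Gaussian and Cauchy laws are of this type.

\begin{thm}\label{sc}
The density of states measure $\EE\nu_0$ has a density $\rho$, which satisfies
$\rho\leq\min(\|\mu\|_\infty,1/2\pi g)$. Almost surely, the spectral measure of
$H$ is purely singular continuous on the set $\{E\,|\,\rho(E)<1/2\pi g\}$.
\end{thm}

\begin{cor}\label{sccor}
Almost surely $H$ has purely singular continuous spectrum in each of the
following cases:

\noindent(i) $\|\mu\|_\infty<1/2\pi g$, for instance if $V(0)$ is uniformly
distributed on an interval of length greater than $2\pi g$;

\noindent(ii) $V(0)$ has a Cauchy distribution of any width.
\end{cor}

Case (i) is immediate. In case (ii), $\rho$ is the convolution of $\mu$ with
the free density of states $(2\pi g)^{-1}{\bf 1}_{[-\pi g,\pi g]}$ \cite{ll},
which is everywhere smaller than $1/2\pi g$.

To prove the theorem we use the function
$$
f_E(V)=\pi^{-1}\liminf_{\eta\downarrow0}\im G(0,0;E+i\eta),
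$$
which is the density of the absolutely continuous part of $\nu_0$. Two facts of
a standard kind are needed. We postpone their proof to Section \ref{lemmas}.

\begin{lem}\label{std}
\begin{itemize}
\item[(i)] $\EE\nu_0$ has a density $\rho\leq\|\mu\|_\infty$. For almost every
$E$, either $f_E=0$ almost surely, or $\EE f_E=\rho(E)>0$.
\item[(ii)] For every $V$, the multiplicity $d(E)$ of the absolutely continuous
part of $H$ is finite for almost every $E$.
\end{itemize}
\end{lem}

We also recall the basic properties of the spectral shift function (see
\cite{si}). If $Q\geq0$ is of trace class, there is a function $\xi_Q\geq0$,
with integral $g\tr Q$, such that for $\im z>0$
\begin{equation}\label{ssf}
\int\frac{\xi_Q(x)}{x-z}\,dx=\log\det(1+gQG(z))
=\int_0^g\tr Q(H+\lambda Q-z)^{-1}d\lambda .
\end{equation}
It is determined by $\tr[(H+gQ-z)^{-1}-G(z)]$, it increases with $Q$, and it is
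at most $1$ if $Q$ has rank one.

\medskip
\noindent{\bf Proof of Theorem \ref{sc}:} {\it Step 1: a bound on the spectral
shift.} Fix $w$ and let $\xi_L=\xi_{P_L}$. The operator $B$ in (\ref{darboux})
is diagonal, so the resolvents of $H+gP_L$ and of $H+g|b_L\rangle\langle b_L|$
have the same diagonal entries. The two perturbations therefore have the same
spectral shift function. Thus $0\leq\xi_L\leq1$, and
\begin{equation}\label{D}
D_L(z):=1+g\langle b_L,G(z)b_L\rangle=\exp\int\frac{\xi_L(x)}{x-z}\,dx .
\end{equation}
By (\ref{ssf}) and Lemma \ref{elem}(iii), for fixed $z$,
$$
\int\frac{\xi_L(x)}{x-z}\,dx=g\sum_nP_L(n)G(n,n;z)+O(\|P_L\|)
\longrightarrow2\pi g\,\EE G(0,0;z)
$$
in $L^1(\PP)$. The $\xi_L$ are bounded in $L^1(\RR)$ and in $L^\infty(\RR)$,
uniformly in $L$ and $V$, and the functions $(x-z)^{-1}$, $z\notin\RR$, span a
dense subspace of $L^2(\RR)$. Hence $\xi:=2\pi g\rho$ satisfies $\xi\leq1$, and
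\begin{equation}\label{weak}
\EE\Bigl|\int(\xi_L-\xi)\phi\,dx\Bigr|\to0\qquad\hbox{for all }\phi\in L^2(\RR).
\end{equation}

In view of Theorem \ref{iid} and stationarity, it remains to show that
$\EE f_E=0$ for almost every $E$ with $\xi(E)<1$. Suppose this is false. By
Lemma \ref{std}(i) there is a compact set $S$ of positive measure on which
\begin{equation}\label{S}
0<\xi(E)<1\qquad\hbox{and}\qquad\EE f_E=\rho(E).
\end{equation}

\smallskip
{\it Step 2: $\xi_L$ does not fluctuate on $S$.} Let $\varphi\in C_0^\infty(\RR)$
be real, with $\varphi^2\leq\mu$. Enlarge the probability space by variables
$\sigma_n\in\{0,1\}$ such that the pairs $(V(n),\sigma_n)$ are independent and
$$
\PP\{\sigma_n=1,\ V(n)\in dv\}=\varphi(v)^2dv .
$$
Let $Q(n)=\sigma_nP_L(n)$, so that $0\leq Q\leq P_L$. Write $T_n$ for the shift
by $n$, and set
$$
\Theta_L(V,\sigma)=\sum_nP_L(n)\,\sigma_n\,f_E(T_nV).
$$
Taking imaginary parts in (\ref{ssf}) and using Fatou's lemma, we find that for
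almost every $E$, almost surely,
\begin{equation}\label{fatou}
\xi_L(E)\geq\xi_Q(E)\geq\int_0^g\Theta_L(V+\lambda Q,\sigma)\,d\lambda .
\end{equation}
By Lemma \ref{elem}(iii), $\Theta_L(V,\sigma)\to2\pi\,\EE\sigma_0f_E$ in
probability. Now the laws of $(V(n)+s\sigma_n,\sigma_n)$ and of
$(V(n),\sigma_n)$ have Hellinger affinity
$$
1-\frac12\int(\varphi(v-s)-\varphi(v))^2dv\geq1-\frac{s^2}2\int\varphi'(v)^2dv .
$$
Affinities multiply over independent sites, and $\sum_nP_L(n)^2\to0$. So the
total variation distance between the laws of $(V+\lambda Q,\sigma)$ and of
$(V,\sigma)$ tends to zero. Hence $\Theta_L(V+\lambda Q,\sigma)$ has the same
limit in probability as $\Theta_L(V,\sigma)$. Since $\Theta_L\geq0$,
(\ref{fatou}) implies
$$
\EE\bigl(2\pi g\,\EE(\sigma_0f_E)-\xi_L(E)\bigr)_+\to0 .
$$
As $\mu$ is lower semicontinuous, $\varphi$ can be chosen so that
$\PP\{\sigma_0=0\}$ is arbitrarily small. By (\ref{S}) we get
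$\EE(\xi(E)-\xi_L(E))_+\to0$ for almost every $E\in S$. Together with
(\ref{weak}) for $\phi={\bf 1}_S$, this gives
\begin{equation}\label{strong}
\EE\int_S|\xi_L-\xi|\,dE\to0 .
\end{equation}

\smallskip
{\it Step 3: neither does $D_L$.} Let $S_\delta$ be the $\delta$-neighbourhood
of $S$, and split $\xi_L-\xi$ into its parts on $S_\delta$ and off $S_\delta$.
By (\ref{strong}), the mean square $L^2$ norm of the first part is at most
$|S_\delta\setminus S|+o(1)$. The boundary value of its Cauchy transform obeys
the same bound up to a constant, since the Hilbert transform is bounded on
$L^2$. The Cauchy transform of the second part is bounded on $S$ by a multiple
of $1/\delta$, and tends to zero there in $L^1(\PP)$ by (\ref{weak}). Letting
$L\to\infty$ and then $\delta\to0$, we conclude from (\ref{D}) that
\begin{equation}\label{Dlim}
D_L(E+i0)\to D(E):=\exp\int\frac{\xi(x)}{x-E-i0}\,dx
\end{equation}
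in measure with respect to $dE\times\PP$, for $E\in S$. The limit is not random
and does not depend on $w$. By (\ref{S}),
$$
c(E):=\frac{\im D(E)}{2\pi g}=\frac{|D(E)|\sin\pi\xi(E)}{2\pi g}>0 .
$$

\smallskip
{\it Step 4: the multiplicity is infinite on $S$.} For given $V$, represent the
absolutely continuous subspace of $H$ as $\int^\oplus\CC^{d(E)}dE$. Denote by
$\hat\psi(E)$ the component at $E$ of the absolutely continuous part of a
vector $\psi$. We have $b_L=(2\im w)^{1/2}h_L(w)$, where
$$
h_L(w)(n)=\frac{\sqrt L}{n+Lw}=\sum_{j\geq0}h_{L,j}(n)\,(w-i)^j,\qquad
h_{L,j}(n)=\frac{\sqrt L\,(-L)^j}{(n+iL)^{j+1}} ,
$$
for $w$ in the disc ${\cal D}=\{|w-i|<1/2\}$. By Lemma \ref{elem}(ii),
$\|h_{L,j}\|^2\leq1+\pi$. Therefore
$$
N_L(E)=\sum_j2^{-j}\|\hat h_{L,j}(E)\|^2
$$
has an integral over $E$ that is bounded uniformly in $L$. The function
$$
\hat h_L(w;E)=\sum_j\hat h_{L,j}(E)(w-i)^j
$$
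is holomorphic in ${\cal D}$, and its norm there is at most
$(2N_L(E))^{1/2}$. For fixed $w$ and almost every $E$ we have
$\im D_L(E+i0)=\pi g\|\hat b_L(E)\|^2$. So (\ref{Dlim}) says that
\begin{equation}\label{norm}
\|\hat h_L(w;E)\|^2\to\frac{c(E)}{\im w}
\end{equation}
in measure, for each $w\in{\cal D}$.

Pass to a subsequence along which (\ref{norm}) holds for almost every $(E,V)$
and for all $w$ in a countable dense subset of ${\cal D}$. By Fatou's lemma and
Lemma \ref{std}(ii), we can choose such a pair $(E,V)$, with $E\in S$, for which
also $c(E)>0$, $\liminf N_L(E)<\infty$ and $d(E)<\infty$. Montel's theorem then
provides a holomorphic map $h:{\cal D}\to\CC^{d(E)}$ with
$\|h(w)\|^2=c(E)/\im w$. A function that is holomorphic in $w$ and
antiholomorphic in $w'$ is determined by its values on the diagonal. Hence
$$
\langle h(w'),h(w)\rangle=\frac{2i\,c(E)}{w-\overline{w'}} .
$$
Cauchy determinants do not vanish, so the vectors $h(w)$ at any number of
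distinct points are linearly independent. This contradicts $d(E)<\infty$. \qed

\section{Proof of Lemmas \ref{elem} and \ref{std}}\label{lemmas}

{\bf Proof of Lemma \ref{elem}:} Part (i) follows from the invertibility of the
Vandermonde matrix of the distinct numbers $e^{ik_j}$. Part (ii) is a direct
computation, in which $\sum_n(1+n^2/L^2)^{-1}$ is compared with an integral.

For (iii), $\tr P_L$ is a Riemann sum for $\int2\im w\,|x+w|^{-2}dx=2\pi$, and
$\|P_L\|\leq2/(L\im w)$. The sequence $P_L(n)$ first increases and then
decreases, so $\sum_n|P_L(n+1)-P_L(n)|\leq2\|P_L\|\to0$. For fixed $N$ we may
therefore replace $X_n$ by $N^{-1}(X_{n+1}+\dots+X_{n+N})$, with an error that
tends to zero in $L^1$. For large $N$ this average is close to $\EE X_0$ in
$L^1$, by the ergodic theorem. \qed

\noindent{\bf Proof of Lemma \ref{std}:} (i) Let $\tilde\mu$ be the bounded
harmonic extension of $\mu$ to the upper half plane. By (\ref{self}),
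\begin{equation}\label{wegner}
\pi^{-1}\EE\im G(0,0;z)=\EE\,\tilde\mu(\Gamma_0(z))\leq\|\mu\|_\infty ,
\end{equation}
which proves the first statement.

For almost every $E$, almost surely, all the boundary values
$G_{mn}=G(m,n;E+i0)$ exist and are finite. They are non-zero, by Privalov's
theorem and the behaviour at $i\infty$, because $t(n)\neq0$ for $n\neq0$. Fix
such an $E$, and let $\Omega_n$ be the event $\im G_{nn}>0$. By (\ref{self})
this event does not depend on $V(n)$. Let $n\neq0$. On $\Omega_n$, adding $s$
to $V(n)$ changes $G_{00}$ into
$$
G_{00}-\frac{s\,G_{0n}G_{n0}}{1+sG_{nn}} .
$$
As $s$ runs through $\RR$, this point moves injectively along a circle
contained in the closed upper half plane. It is therefore real for at most one
$s$. Since $V(n)$ has a density, $\Omega_n\subset\Omega_0$ up to a null set.
The two events have the same probability, so $\Omega_0$ is shift invariant and
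has probability $0$ or $1$. In the first case $f_E=0$ almost surely. In the
second, $\im\Gamma_0(E+i0)>0$ almost surely, and bounded convergence in
(\ref{wegner}) gives
$$
\rho(E)=\EE\,\tilde\mu(\Gamma_0(E+i0))=\EE f_E>0 .
$$

(ii) Suppose that $d(E)\geq N$ on a bounded measurable set $I$. Then $H$ has a
reducing subspace on which it acts as multiplication by $E$ in $L^2(I;\CC^N)$.
Let $K$ act on this subspace with the principal value kernel $1/\pi(E-E')$, and
let $K=0$ on the orthogonal complement. Then $\|K\|\leq1$, and $[H,K]$ is an
operator of finite rank with trace $N|I|/\pi$. The operator $A_L^2$ is of trace
class and tends strongly to $1$, and $H$ is bounded on the subspace. By the
cyclicity of the trace and Corollary \ref{gauge}(i),
$$
\frac{N|I|}\pi=\lim_{L\to\infty}\tr A_L^2[H,K]
=-\lim_{L\to\infty}\tr\,[H,A_L^2]K\leq4g(1+\pi).
$$
The set where $d(E)\geq N$ thus has measure $O(1/N)$. \qed

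\end{document}
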